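\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\cone}{cone}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Superrigid actions of torsion-free groups]{Continuous orbit equivalence superrigid actions of torsion-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jiang found minimal, topologically free actions of certain wreath product groups that are superrigid for continuous orbit equivalence. We show that every infinite, finitely generated, torsion-free group has a free minimal action on the Cantor set with this property. This applies to $\Z^d$ and to free groups, which have no superrigid actions in the measurable setting. One ingredient is that an infinite finitely generated group has a free minimal Cantor action with only trivial continuous cocycles exactly when it is one-ended. For free products we instead take the Fra\"iss\'e limit of a class of minimal actions that is closed under both joinings and continuous orbit equivalence.
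\end{abstract}

\maketitle

\section{Introduction}

Throughout, groups are countable and discrete and act by homeomorphisms. A \textit{Cantor action} is an action on the Cantor set. Conjugacy of actions allows an isomorphism between the acting groups.

Two actions on compact Hausdorff spaces are continuously orbit equivalent if some homeomorphism matches their orbits with continuous orbit cocycles. Li \cite{Li} began the systematic study of this relation. For topologically free actions, he showed that it amounts to an isomorphism of the transformation groupoids, or to an isomorphism of the reduced crossed products that preserves the canonical Cartan subalgebras. An action is \textit{continuous orbit equivalence superrigid} if every topologically free action, of any group, that is continuously orbit equivalent to it is conjugate to it. On a connected space continuous cocycles are constant and this property is automatic. The case of interest is that of Cantor actions.

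The model for this notion is the measurable theory, where superrigidity theorems were proved in \cite{Fu,Po,Ki} and many later papers. There the acting group must itself be somewhat rigid. By Ornstein and Weiss \cite{OW}, no infinite amenable group has a superrigid free ergodic action. Neither does $\F_n$: replacing the action of one generator by an action of $\Z^2$ with the same orbits produces a free action of $\Z^2*\F_{n-1}$.

In the topological setting, Boyle and Tomiyama \cite{BT} proved that continuously orbit equivalent minimal actions of $\Z$ are conjugate. Further results concern odometers \cite{CM,GPS}, the infinite dihedral group \cite{Ji2} and full shifts \cite{Li,CJ,Co}. They restrict the second action or its group, or else treat actions with fixed points. Jiang \cite{Ji} removed both limitations for the left-right wreath product action of $\frac{\Z}{p\Z}\wr_{\Gamma_1}(\Gamma_1\times\Gamma_1)$, for suitable non-amenable groups $\Gamma_1$. This action is minimal, topologically free and superrigid. It is not free, and the proof relies on the wreath product structure and on Popa's measurable cocycle superrigidity theorem.

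It is natural to ask which groups have such actions. We show that among finitely generated torsion-free groups there is no obstruction at all.

\begin{thm}\label{thm: main}
Every infinite, finitely generated, torsion-free group admits a free minimal Cantor action that is continuous orbit equivalence superrigid.
\end{thm}

As far as we know, this is new already for $\Z^2$, for surface groups and for $\F_2$. Torsion cannot simply be allowed. In a free Cantor action of $\frac{\Z}{4\Z}*\frac{\Z}{3\Z}$, the first factor has a clopen fundamental domain, so it can be replaced by $(\frac{\Z}{2\Z})^2$ without changing the groupoid.

For one-ended groups, Theorem \ref{thm: main} follows from the next result. It is a counterpart for free minimal actions of the theorem of Chung--Jiang \cite{CJ} and Cohen \cite{Co} on full shifts.

\begin{thm}\label{thm: one end}
Let $\Gamma$ be an infinite finitely generated group. Then $\Gamma$ admits a free minimal Cantor action that is continuous cocycle superrigid (see \S\ref{subsection: coe}) if and only if $\Gamma$ has one end. If $\Gamma$ has one end and no non-trivial finite normal subgroup, this action can be chosen to be continuous orbit equivalence superrigid as well.
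\end{thm}

The closest earlier result for minimal actions that we know is due to Clark and Sadun \cite{CS}. They built a free minimal $\Z^2$-subshift on which every integer cocycle has the same mean as a homomorphism.

Let us describe the proofs. We construct a free minimal action $\Gamma\act Z$ as an inverse limit of subshifts of finite type $Z_n$ that admit local homotopies. These subshifts are a variant of the contractible subshifts of Poirier and Salo \cite{PS}; see also \cite{Me}. The idea of reaching minimal systems through strongly irreducible ones is that of \cite{FT,FTV}. We arrange that $Z$ and $Z_n$ have the same patterns on thin sets. Then every cocycle on $Z$ comes from some $Z_n$, even if $\Gamma$ is not finitely presented. For one-ended groups we trivialize it there by rerouting paths, as in \cite{Sc,CJ,Co}.

By Theorem \ref{thm: one end}, this cannot work for free products. We therefore keep the non-trivial orbit cocycles, and arrange that all the actions they produce are conjugate. We consider actions on powers of $Z$ in which each coordinate is moved by its own orbit cocycle. The main technical result, Theorem \ref{thm: minimal sets}, says that their minimal subsets are open pieces of diagonals. This is a twisted form of topological minimal self-joinings \cite{dJ}. Every such action has an integer degree, and degree one forces any continuously orbit equivalent action to be an action of the same group. The minimal actions of degree one form a class closed under joinings and under continuous orbit equivalence. Its projective Fra\"iss\'e limit is then superrigid, because it is unique. Such limits were introduced in \cite{IS}, and were applied to minimal actions of free groups in \cite{DMT}.

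Section \ref{section: prelim} collects notation and some geometry of free products. In Section \ref{section: cocycles} we construct $Z$ and prove Theorem \ref{thm: one end}. Section \ref{section: minimal} describes the minimal subsets of twisted powers, and Section \ref{section: coe} completes the proof of Theorem \ref{thm: main}. We close with some questions in Section \ref{section: questions}.

\section{Preliminaries}\label{section: prelim}

\subsection{Continuous orbit equivalence and cocycles}\label{subsection: coe}

A continuous \textit{cocycle} for $\Gamma\act X$ is a continuous map $c:\Gamma\times X\to H$ into a group such that $c(gg',x)=c(g,g'x)c(g',x)$. It is \textit{trivial} if $c(g,x)=L(gx)^{-1}\delta(g)L(x)$ for a homomorphism $\delta:\Gamma\to H$ and a continuous map $L:X\to H$. The action is \textit{continuous cocycle superrigid} if all its continuous cocycles are trivial.

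Let $\Gamma\act X$ be a free Cantor action. A topologically free action of a group $H$ that is continuously orbit equivalent to it may be regarded as an action on $X$. There are then continuous cocycles $c:\Gamma\times X\to H$ and $c':H\times X\to\Gamma$ with
\[gx=c(g,x)x,\qquad hx=c'(h,x)x,\]
and $c(\cdot,x)$ and $c'(\cdot,x)$ are mutually inverse bijections \cite[Lemmas 2.8 and 2.10]{Li}. We call $H\act X$ a \textit{rearrangement} of $\Gamma\act X$. It is again free. If $\Gamma$ is finitely generated, then so is $H$, and the two word metrics on each orbit are bi-Lipschitz equivalent.

A \textit{measure} is a finitely additive function on compact open sets with values in $\mathbb R$ or in $\Z/q\Z$. It is \textit{normalized} if its total mass is $1$. A rearrangement has the same invariant measures as the original action.

\subsection{Subshifts}

Let $\Gamma$ have a finite symmetric generating set $S$. Put $d(g,g')=|g^{-1}g'|$ and let $B_r$ be the ball of radius $r$ about $e$. The boundary $\partial E$ of $E\subseteq\Gamma$ consists of the endpoints of the edges of the Cayley graph that join $E$ to its complement. A set is \textit{$\sigma$-separated} if its distinct points are more than $\sigma$ apart, and \textit{$\sigma$-dense} if it meets every ball of radius $\sigma$.

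The group acts on configurations by $(gx)(v)=x(g^{-1}v)$, so $p^{-1}x$ is $x$ as seen from the site $p$. A subshift of finite type has \textit{window} $r$ if it is defined by patterns on $B_r$. If two of its points agree on $(\partial E)B_{2r}$, we may \textit{splice} them, using one on $E$ and the other off $E$.

\subsection{Free products}\label{subsection: free products}

Let $\Gamma$ be finitely generated and torsion-free. By the theorems of Grushko and Stallings \cite{St},
\begin{equation}\label{eq: grushko}
\Gamma=A_1*\cdots*A_k*\F_l
\end{equation}
with each $A_i$ finitely generated and one-ended. We let $S$ consist of generators of the $A_i$, a basis of $\F_l$, and their inverses.

A \textit{letter} is a non-trivial element of some $A_i$, a basis element of $\F_l$, or the inverse of a basis element. Its \textit{kind} is $i$ in the first case and the letter itself otherwise. Every element has a unique reduced spelling, and its length is the sum of the lengths of its letters. We write $p\preceq v$ if $p$ is a prefix of $v$, and put $\cone(p)=\{v:p\preceq v\}$. Every path leaving $\cone(p)$ passes through $p$, and $p^{-1}\cone(p)$ depends only on the kind of the last letter of $p$. An infinite set lies in a bounded neighborhood of at most one coset $gA_i$.

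If $k+l\geq2$, we group the factors to write $\Gamma=\Gamma_1*\Gamma_2$ with both $\Gamma_i$ infinite. Let $C_i$ consist of $e$ and the elements whose first letter lies in $\Gamma_i$. Every infinite set with finite boundary contains sets $gC_1$ arbitrarily far from its boundary. The space of ends is a Cantor set. Apart from the countably many ends of cosets $gA_i$, its points are the infinite reduced words.

Part (c) of the next lemma is standard; compare \cite{PW}.

\begin{lem}\label{lem: geometry}
\begin{enumerate}
\item[(a)] For every $\rho$ there is $\rho'$ such that if $\partial E\subseteq pB_\rho$ and $e\notin E$, then every $v\in E$ has a prefix in $pB_{\rho'}$.
\item[(b)] Let $k+l\geq 2$. For every $\Lambda$ there is $\Lambda'$ with the following property. If $f,f'$ are $\Lambda$-bi-Lipschitz bijections of $\Gamma$ and $f(gC_i)\triangle f'(gC_i)$ is finite for $i=1$ or $2$, then $d(f(g),f'(g))\leq\Lambda'$.
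\item[(c)] If $A$ is finitely generated and one-ended and $f:A\to\Gamma$ is a bi-Lipschitz embedding, then $f(A)$ lies in a bounded neighborhood of a coset $gA_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Consecutive prefixes of $v$ are adjacent or lie in a common coset $gA_i$. Such a coset meets $pB_\rho$ in a set of diameter at most $2\rho$. If all prefixes are far from $p$, one-endedness lets us join consecutive ones without meeting $pB_\rho$. This gives a path from $e$ to $v$ that avoids $\partial E$, which is impossible.

(b) Put $\phi(v)=g^{-1}f^{-1}f'(gv)$. Then $E=\phi(C_i)$ differs from $C_i$ by a finite set, and $\partial E$ lies in a ball of bounded radius about $\phi(e)$. Fix distinct non-trivial $a,a'\in\Gamma_1$ and $b,b'\in\Gamma_2$, and join each of $aC_2$, $a'C_2$, $bC_1$, $b'C_1$ to $e$ by a geodesic. If $\phi(e)$ is far from $e$, the ball meets at most one of these four sets and none of the geodesics. So some connected set avoids $\partial E$ and contains infinite parts of both $C_1$ and $C_2$, a contradiction.

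(c) By one-endedness there is $n$ such that, for every $p$, either $\cone(p)$ or its complement contains at most $n$ points of $f(A)$. The sites $p$ whose cone contains infinitely many points of $f(A)$ form a chain of prefixes. This chain is finite, since otherwise the complements of its cones would exhaust $\Gamma$. Let $p$ be its last member. For each letter $a$ with $p\prec pa$, the at most $n$ points of $f(A)$ in $\cone(pa)$ are boundedly close to $pa$. So $f(A)$ is boundedly close to $\bigcup_ipA_i$, and by one-endedness to a single $pA_i$.
\end{proof}

\section{Continuous cocycle superrigidity for one-ended groups}\label{section: cocycles}

Until the proof of Theorem \ref{thm: one end}, $\Gamma$ is finitely generated and not virtually cyclic. Hence $|B_\sigma|/\sigma$ is unbounded \cite{WD}.

\begin{definition}
A subshift of finite type $X$ is \textit{soft} if the following hold.
\begin{enumerate}
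\item[(S1)] There are $\rho$ and a map $\Theta:X\times X\times2^\Gamma\to X$ such that $\Theta(x,x',T)(g)$ depends only on $g$ and the restrictions of $x,x',T$ to $gB_\rho$. It equals $x(g)$ if $gB_\rho\cap T=\emptyset$, and $x'(g)$ if $gB_\rho\subseteq T$.
\item[(S2)] Every free $\Gamma$-action on a compact metrizable zero-dimensional space has a continuous equivariant map into $X$.
\end{enumerate}
\end{definition}

We do not ask $\Theta$ to be equivariant. By (S1), patterns on sets that are far apart can be realized simultaneously. Products of soft subshifts are soft.

It suffices to check (S1) for one fixed second argument $x_0$. Indeed, let $T_t=\{g:gB_t\subseteq T\}$. For large $t$, both $\Theta(x,x_0,T)$ and $\Theta(x',x_0,\Gamma\setminus T_{3t})$ equal $x_0$ near $\partial T_{2t}$. We may splice them, using the second on $T_{2t}$.

For $s\neq e$, let $K_s$ be the subshift of all $\kappa:\Gamma\to\{1,2,3\}$ with $\kappa(gs)\neq\kappa(g)$ for all $g$. Then $s$ has no fixed point in $K_s$. For a non-empty clopen set $W\subseteq X$, put
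\[X[W,\sigma]=\left\{(x,M)\in X\times2^\Gamma:\ \begin{array}{l}M\text{ is $\sigma$-separated and $2\sigma$-dense,}\\ p^{-1}x\in W\text{ for all }p\in M\end{array}\right\}.\]
The points of $M$ are called \textit{markers}.

\begin{lem}\label{lem: soft}
The subshifts $K_s$ are soft. If $X$ is soft and $W\subseteq X$ is clopen and non-empty, there is $\ell$ such that the following hold for all $\sigma\geq2\ell$.
\begin{enumerate}
\item[(i)] If $x\in X$ and $M$ is $\sigma$-separated, we can change $x$ on $MB_\ell$, by an equivariant local rule, to a point $x'\in X$ with $p^{-1}x'\in W$ for all $p\in M$.
\item[(ii)] $X[W,\sigma]$ is soft.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\kappa_0\in K_s$. To define $\Theta(\kappa,\kappa',T)$, use $\kappa$ off $T$, and use $\kappa'$ at $g$ if $g,gs,gs^{-1}\in T$. Color the other sites greedily in three rounds, in the order given by $\kappa_0$. Greedy coloring along a fine clopen partition gives (S2).

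(i) Let $W$ be determined on $B_t$, fix $w\in W$ and put $\ell=t+3\rho$. For each $p\in M$, replace $p^{-1}x$ by $\Theta(p^{-1}x,w,B_{t+\rho})$. These operations read and write disjoint balls $pB_\ell$. The result lies in $X$ because $X$ is closed.

(ii) Over a free zero-dimensional action, a greedy choice along a fine clopen partition gives a continuous equivariant family of maximal $\sigma$-separated sets. With (i), this proves (S2). For (S1), fix $(x_0,M_0)\in X[W,\sigma]$ with $M_0$ maximal $\sigma$-separated. Given $(x,M)$ and $T$, put
\begin{align*}
M'&=\{p\in M:pB_{4\sigma}\not\subseteq T\},\\
M''&=\{p\in M_0:pB_\sigma\subseteq T,\ d(p,M')>\sigma\},\\
T'&=\{g\in T:d(g,M')>\ell\}.
\end{align*}
We claim that $(\Theta(x,x_0,T'),M'\cup M'')$ lies in $X[W,\sigma]$. Its first entry agrees with $x$ on $M'B_t$ and with $x_0$ on $M''B_t$, and $M'\cup M''$ is $\sigma$-separated. To check density, let $g\in\Gamma$ and take $p\in M\cap gB_{2\sigma}$. If $p\notin M'$, then $gB_{2\sigma}\subseteq T$. So a point of $M_0\cap gB_\sigma$ either lies in $M''$ or is within $\sigma$ of $M'$. This proves the claim. The locality and boundary conditions in (S1) are clear from the formulas.
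\end{proof}

\begin{definition}\label{def: tower}
A \textit{tower} is a sequence $Z_0\leftarrow Z_1\leftarrow\cdots$ in which $Z_0$ is a point and each $Z_{n+1}$ is either $Z_n\times K_s$ or $Z_n[W,\sigma]$, with the forgetful map to $Z_n$. We require the following.
\begin{enumerate}
\item[(T1)] Every $s\neq e$ is used at some step.
\item[(T2)] For every $n$ and every clopen subset of $Z_n$, there is $N\geq n$ such that its preimage in $Z_N$ is empty or is the set $W$ used to form $Z_{N+1}$.
\item[(T3)] If $Z_{n+1}=Z_n[W,\sigma]$, then $\sigma\geq2\ell$ and $|B_\sigma|>n(\sigma+\ell+1)|B_\ell|$.
\end{enumerate}
We write $Z=\varprojlim Z_n$ and $\pi_n:Z\to Z_n$. These maps need not be onto.
\end{definition}

Towers exist by a diagonal enumeration, and we are free to insert further steps. Call $T\subseteq\Gamma$ \textit{$n$-thin} if $|T\cap gB_t|\leq n(t+1)$ for all $g$ and $t$.

\begin{lem}\label{lem: tower}
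For every tower, the following hold.
\begin{enumerate}
\item[(i)] $\Gamma\act Z$ is a free minimal Cantor action.
\item[(ii)] $Z$ and all $Z_n$ have invariant probability measures of full support.
\item[(iii)] If $\Gamma$ is torsion-free, each $Z_n$ has a normalized invariant measure with integer values. Moreover, $Z$ has a normalized invariant measure with values in $\Z/q\Z$ for every $q\geq2$.
\item[(iv)] If $x\in Z_n$ and $T$ is $n$-thin, there is $z\in Z$ with $\pi_n(z)|_T=x|_T$.
\end{enumerate}
\end{lem}

\begin{proof}
Freeness follows from (T1) and minimality from (T2). This gives (i).

For $s\neq e$, choose a permutation $\tau$ of a finite set $F$ without fixed points. If $s$ has finite order, let $\tau$ be a cycle of that order. Otherwise let $\tau$ consist of a $2$-cycle and a $3$-cycle. Put
\[\Omega_s=\{\omega:\Gamma\to F:\ \omega(gs)=\tau\omega(g)\text{ for all }g\}.\]
This is a product of copies of $F$ indexed by $\Gamma/\langle s\rangle$, and $s$ has no fixed point in it. Normalized $\tau$-invariant measures on the sets $F$ give a normalized invariant product measure on the free action $\prod_s\Omega_s$. We may use uniform measures. In the torsion-free case we may also give weight $-1$ to the points of the $2$-cycle and weight $1$ to those of the $3$-cycle. By (S2), these measures push forward to every soft subshift.

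An invariant probability measure on $Z_n[W,\sigma]$ projects to one that charges $W$. Averaging over $W$ gives full support on $Z_n$. Limits along a subsequence give the measures on $Z$, and there full support follows from minimality. This proves (ii) and (iii).

For (iv), suppose $Z_{n+1}=Z_n[W,\sigma]$. By (T3), the complement of $TB_\ell$ is $\sigma$-dense. So a maximal $\sigma$-separated subset of it is $2\sigma$-dense. By Lemma \ref{lem: soft}(i), we can change $x$ off $T$ so that it lifts to $Z_{n+1}$. Coloring steps need no change. Now iterate and use compactness.
\end{proof}

\begin{definition}\label{def: twisted}
Let $X$ be $Z$ or some $Z_n$, let $I$ be a countable discrete set, and let $Y\subseteq X^m\times I$ be open, where $m\geq1$. A point $y\in Y$ has \textit{coordinates} $y_1,\dots,y_m$ and an \textit{index} in $I$. A \textit{twisted action} of a finitely generated group $A$ over $X$ is an action on such a set $Y$, together with maps $f_j^y:A\to\Gamma$ that depend continuously on $y$, such that
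\begin{equation}\label{eq: twisted}
(g^{-1}y)_j=f_j^y(g)^{-1}y_j,\qquad f_j^y(gg')=f_j^y(g)f_j^{g^{-1}y}(g').
\end{equation}
We require all $f_j^y$ to be $\Lambda$-bi-Lipschitz embeddings for a single $\Lambda$. If $A=\Gamma$ and all $f_j^y$ are bijective, we call $Y$ a \textit{twisted power} of \textit{dimension} $m$.
\end{definition}

Thus, as we walk from $e$ to $g$ in $A$, the $j$-th coordinate walks from $e$ to $f_j^y(g)$. The maps $c_j(g,y)=f_j^y(g^{-1})^{-1}$ are cocycles. A twisted action over $Z_n$ pulls back to one over $Z$, or over $Z_N$ for $N\geq n$, which we call its \textit{base change}.

\begin{lem}\label{lem: descent}
Let $Y$ be a compact twisted action of $A$ over $Z$ and let $c:A\times Y\to H$ be a continuous cocycle. For all large $n$, the pair $(Y,c)$ is the base change of a compact twisted action $Y_n$ over $Z_n$ with a continuous cocycle. If $Y$ is a twisted power, so is $Y_n$.
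\end{lem}

\begin{proof}
Consider membership of $y$ in $Y$ and, for generators $s$ of $A$, the index of $s^{-1}y$ and the values $f_j^y(s)$ and $c(s^{-1},y)$. For some $n_0$ and $r$, all these depend only on the index of $y$ and the patterns $\pi_{n_0}(y_j)|_{B_r}$. For large $n$, every such pattern seen in $Z_n$ is seen in $Z$. So the same rules define a set $Y_n$ and a way to move its points along edges of the Cayley graph of $A$.

Call a closed path \textit{taut} if the distance between any two of its vertices equals their distance along the path. A closed path that is not taut splits along a geodesic into two shorter ones. Hence taut paths generate all relations of $A$. A geodesic or taut path $\gamma$ has at most $4t+2$ vertices in any ball of radius $t$. So there is $C$, independent of $\gamma$, such that $f_j^z(\gamma)B_{r+\Lambda}$ is $C$-thin for all $z\in Y$.

Let $n\geq C$ and $y\in Y_n$, and let $\gamma$ be such a path starting at $e$. We claim that moving $y$ along $\gamma$ produces the same indices and values as moving some $z\in Y$. Suppose this holds for an initial segment of $\gamma$. Then the sites of $y_j$ read along this segment and at the next vertex lie in a $C$-thin set. By Lemma \ref{lem: tower}(iv), some point of $Y$ with the same index agrees with $y$ on these sets. That point serves for the segment extended by one edge, and the claim follows by induction.

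The claim for taut paths shows that we have an action and cocycles on $Y_n$. The claim for geodesics gives the bi-Lipschitz bounds. If $Y$ is a twisted power, then $S\subseteq f_j^y(B_\Lambda)$ for all $y\in Y$, and hence for all $y\in Y_n$ when $n$ is large. By \eqref{eq: twisted}, each $f_j^y$ is then onto.
\end{proof}

\begin{thm}\label{thm: ccsr}
Let $A$ be finitely generated and one-ended, and let $\phi_1,\dots,\phi_m:A\to\Gamma$ be homomorphisms that are bi-Lipschitz embeddings. For every tower, the action of $A$ on $Z^m$ through $(\phi_1,\dots,\phi_m)$ is continuous cocycle superrigid. Its invariant locally constant functions are constant.
\end{thm}

\begin{proof}
An invariant locally constant function comes from one on some $Z_n^m$, which is constant by (S1). By Lemma \ref{lem: descent}, it remains to trivialize a continuous cocycle $c:A\times Z_n^m\to H$. Let its values on generators be determined on $B_r$.

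\textbf{Claim 1}: There is $R$ such that $c(g,x)$ depends only on $g$, $P(x)$ and $P(gx)$, where $P(x)=(x_j|_{B_R})_j$.

We can compute $c(g^{-1},x)$ along any path from $e$ to $g$ in $A$, reading $x_j$ on $\phi_j(a)B_r$ at the vertex $a$. A change of $x_j$ on a ball $vB_\rho$ is thus seen only from a set of vertices of bounded diameter. Since $A$ is one-ended, there is $R'$ such that some path from $e$ to $g$ avoids this set whenever $v\notin B_{R'}\cup\phi_j(g)B_{R'}$. Such a change does not alter $c(g^{-1},x)$.

Fix $x_0\in Z_n$. Replace $x_j$ by $\Theta(x_j,x_0,T)$, and let $T$ grow one site at a time from $\emptyset$ to the complement of $B_{R'}\cup\phi_j(g)B_{R'}$. Do this for each $j$. By continuity, $c(g^{-1},x)$ is unchanged. The resulting point depends only on the restrictions of the $x_j$ to $B_R\cup\phi_j(g)B_R$, where $R=R'+2\rho$. This proves Claim 1.

\textbf{Claim 2}: The cocycle $c$ is trivial.

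Write $c(g,x)=\gamma_g(P(gx),P(x))$. By (S1), $\gamma_g$ is defined on all pairs of patterns when $g$ is long. When $g$, $g'$ and $g'g$ are all long, we have
\[\gamma_{g'g}(q',p)=\gamma_{g'}(q',q)\gamma_g(q,p)\quad\text{for all patterns }p,q,q'.\]
Fix a pattern $p_0$. It follows that $L(p)=\gamma_g(q,p_0)^{-1}\gamma_g(q,p)$ is independent of $q$ and of the long element $g$.

Fix $a\in A$ and take $g$ very long. Given $x$, choose $x'$ that agrees with $x$ on a large ball and has $P(gax')=p_0$. Then
\[c(a,x)=c(g,ax')^{-1}c(ga,x')=L(P(ax))^{-1}\gamma_g(p_0,p_0)^{-1}\gamma_{ga}(p_0,p_0)L(P(x)).\]
So the cocycle $L(P(ax))c(a,x)L(P(x))^{-1}$ does not depend on $x$, and is therefore a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: one end}]
Let $\Gamma$ be one-ended. By Lemma \ref{lem: tower} and Theorem \ref{thm: ccsr}, $\Gamma\act Z$ is free, minimal and continuous cocycle superrigid.

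Assume also that $\Gamma$ has no non-trivial finite normal subgroup, and let $H\act Z$ be a rearrangement. Write $c(g,x)=L(gx)^{-1}\delta(g)L(x)$ and $\psi(x)=L(x)x$, so that $\psi(gx)=\delta(g)\psi(x)$. Since $L$ has finite range and $c(\cdot,x)$ is injective, $\delta$ has finite kernel. Hence $\delta$ is injective. If $h\psi(x)=\psi(x')$, then $x'=gx$ for some $g$, and freeness gives $h=\delta(g)$. Thus $\psi$ is injective, and the clopen sets $h\psi(Z)$, for $h\in H/\delta(\Gamma)$, are disjoint. Each has measure $1$ for an invariant probability measure of full support. So $\delta$ and $\psi$ are onto, and they form a conjugacy.

Conversely, let $\Gamma$ have more than one end and act freely on a Cantor set $X$. By \cite{St}, $\Gamma$ acts without inversion on a tree, with finite edge stabilizers, and some $g\in\Gamma$ translates an axis by $\tau\geq1$. Fix a vertex $o$ and an oriented edge $\epsilon$ on the axis, and let $F$ be the stabilizer of $\epsilon$. Let $\phi$ be a continuous $F$-invariant map from $X$ to a free group. For $x\in X$, label the edge $\gamma\epsilon$ by $\phi(\gamma^{-1}x)$, its reverse by the inverse element, and all other edges by $e$. The product $c(\gamma,x)$ of the labels from $\gamma^{-1}o$ to $o$ is a continuous cocycle.

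Choose $x$ in a $\langle g\rangle$-minimal set and an $F$-invariant clopen neighborhood $U$ of $Fx$. Call $\gamma\epsilon$ marked if $\gamma^{-1}x\in U$. Marked edges occur along the axis with bounded gaps. By freeness, the gaps exceed $\tau$ if $U$ is small. Again by freeness, we can partition $U$ into $F$-invariant clopen pieces so that consecutive marked edges on the axis correspond to different pieces. Let $\phi$ send the pieces to distinct free generators and $X\setminus U$ to $e$. The labels along the axis then spell a reduced word, so all limit points of $|c(g^n,x)|/n$ lie in $(0,1)$. If $c$ were trivial, this ratio would converge to the cyclically reduced length of $\delta(g)$, which is an integer. So $c$ is not trivial.
\end{proof}

\section{Minimal subsets of twisted powers}\label{section: minimal}

In this section and the next, $\Gamma$ is as in \eqref{eq: grushko} with $k+l\geq2$.

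For an invariant measure $\nu$ on $X$, we also write $\nu$ for the product of $\nu^m$ with counting measure on $X^m\times I$. It is invariant under every twisted action, since each group element acts piecewise by translating the coordinates and changing the index.

\begin{lem}\label{lem: degree}
Let $Y$ be a non-empty compact twisted power over $X$. There is a positive integer $\deg Y$ such that $\nu(Y)=\deg Y$ for every normalized invariant measure $\nu$ on $X$, modulo $q$ if $\nu$ takes values in $\Z/q\Z$. Base change preserves the degree, and in particular non-emptiness. A compact subset of a twisted power contains only finitely many compact open invariant sets.
\end{lem}

\begin{proof}
Let $X=Z_n$, and let $\nu_1,\dots,\nu_m$ be normalized invariant measures with values in the same ring. Fix $j$. The mass of $Y_x=\{y\in Y:y_j=x\}$ for $\prod_{i\neq j}\nu_i$ is a locally constant function of $x$. For $p\in\Gamma$, send $y\in Y_x$ to $g^{-1}y$, where $f_j^y(g)=p$. This is a bijection onto $Y_{p^{-1}x}$ given piecewise by translations. So the function is invariant, and it is constant by (S1). Hence $(\prod_i\nu_i)(Y)$ does not depend on $\nu_j$.

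Changing one measure at a time, we find that $\nu(Y)$ does not depend on $\nu$. By Lemma \ref{lem: tower}, it is both an integer and positive. Reducing the integer-valued measure modulo $q$ gives the congruence. Pushing measures forward handles base change, and with Lemma \ref{lem: descent} also the case $X=Z$. Finally, the compact open invariant subsets of a compact set form a Boolean ring of sets of bounded measure. Its non-empty members have measure at least $1$, so it is finite.
\end{proof}

A point $y$ of a twisted power has an \textit{$(i,j)$-coincidence} if there is $b\in\Gamma$ with
\[y_j=by_i\quad\text{and}\quad\sup_gd(f_j^y(g),bf_i^y(g))<\infty.\]
We say that $y$ \textit{has a coincidence} if this holds for some $i\neq j$. By Lemma \ref{lem: geometry}(b), the supremum is then at most $\Lambda'$, and in particular $|b|\leq\Lambda'$. So the set of points with an $(i,j)$-coincidence is closed. It is invariant by \eqref{eq: twisted}.

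Let $\sim$ be an equivalence relation on $\{1,\dots,m\}$. Choose a set $J$ of representatives, and let $\bar\jmath$ be the representative of $j$. The \textit{diagonal} $Y^\sim$ is the set of pairs $(y,(b_j)_{j\notin J})$ with $y\in Y$ and $y_j=b_jy_{\bar\jmath}$. We let $g^{-1}$ act on $y$ as before and replace $b_j$ by $f_j^y(g)^{-1}b_jf^y_{\bar\jmath}(g)$. Regarding $(b_j)$ as part of the index makes $Y^\sim$ a twisted power of dimension $|J|$.

Now let $Y$ be over $Z$ and let $M\subseteq Y$ be minimal. Put $i\sim j$ if the points of $M$ have an $(i,j)$-coincidence. The elements $b_j$ are bounded, and unique because $Z$ is free. So $M$ embeds in $Y^\sim$ as a compact invariant set, and there it has no coincidences.

\begin{thm}\label{thm: minimal sets}
There is a tower with the following property. Every minimal subset $M$ of a compact twisted power $Y$ over $Z$ is open in the corresponding diagonal $Y^\sim$.
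\end{thm}

We prepare for the proof by working over a single $Z_n$. Let $\cD$ be a twisted power of dimension $m$ over $Z_n$, and let $K\subseteq\cD$ be compact and open. Choose a window $r$ for $Z_n$ so large that the index of $y$ and the patterns $y_j|_{B_r}$ decide whether $y\in K$. If $y\in K$, they should also determine $f_j^y(s)$ and the index of $s^{-1}y$ for $s\in S$. We say that $y$ \textit{leaves $K$} along a path $\gamma$ starting at $e$ if $g^{-1}y\notin K$ for some vertex $g$ of $\gamma$. Induction along $\gamma$ gives the following principle.
\begin{enumerate}
\item[(R)] Following $\gamma$ up to the first such vertex reads $y_j$ only on $f_j^y(\gamma)B_r$. A tuple that has the same index as $y$ and agrees with it on these sites produces the same indices and the same values of the $f_j$. It leaves $K$ at the same vertex, if at all.
\end{enumerate}

The set $E_j=f_j^y(C_1)$ has its boundary in $B_{\Lambda^2}$. It is therefore determined by the restriction of $f_j^y$ to a fixed finite set. Fix $R\geq\Lambda^2+2r$ so large that, for $y\in K$, the sets $E_j$ depend only on the index and the patterns $y_j|_{B_R}$. A \textit{cylinder} is a subset of $K$ obtained by fixing these data. Put
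\[\Omega_i=\{y:g^{-1}y\in K\text{ for all }g\in C_i\},\qquad i=1,2.\]
By (R), for $y$ in a given cylinder, membership in $\Omega_1$ depends only on the restrictions $y_j|_{E_j}$. Membership in $\Omega_2$ depends only on the restrictions to the complements of the $E_j$.

\begin{lem}\label{lem: interior}
If $K$ contains no non-empty compact open invariant set, then $\Omega_1$ has empty interior.
\end{lem}

\begin{proof}
Let $V_i$ be the interior of $\Omega_i$. For $e\neq a\in\Gamma_1$ we have $aC_2\subseteq C_1$, so $a^{-1}V_1\subseteq V_2$. The same holds with the roles exchanged. Using an invariant measure of full support, we see that $V_1$ and $V_2$ have the same finite measure, and so $a^{-1}\overline{V_1}=\overline{V_2}$. Every element of $\Gamma_1$ is a quotient of two non-trivial ones. Hence $\overline{V_1}$ is $\Gamma_1$-invariant and equals $\overline{V_2}$. By symmetry, this set $V\subseteq K$ is $\Gamma$-invariant.

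By splicing, each cylinder is a product $Q_1\times Q_2$, where $Q_1$ records the restrictions to the $E_j$ and $Q_2$ those to their complements. Its intersection with $V$ has both the form $F_1\times Q_2$ and the form $Q_1\times F_2$. So $V$ is a union of cylinders. It is then compact and open, and hence empty.
\end{proof}

The next proposition is the heart of the construction. We start from a configuration generated by a finite automaton and insert patches after certain long words. Since $K$ has no coincidences, different coordinates can be led to different words, and so can be steered independently.

\begin{proposition}\label{prop: key}
Assume that no point of $K$ has a coincidence, and that $K$ contains no non-empty compact open invariant set. Then there are $x^*\in Z_n$ and $R_0$ with the following property. Every $y\in K$ whose coordinates are all translates of $x^*$ leaves $K$ along a path of length at most $R_0$.
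\end{proposition}

\begin{proof}
\textbf{Step 1}. We construct a background configuration $x^0\in Z_n$.

For each pattern of $Z_n$ on $B_{2r}$, fix a point of $Z_n$ extending it. Start with any point of $Z_n$. For $t=1,2,\dots$ and each site $p$ with $t$ letters, replace the configuration on $\cone(p)$ by the fixed extension of its current pattern on $pB_{2r}$. Each replacement is a splice. The pattern on $pB_{2r}$ is not altered at this or any later stage. Let $x^0$ be the limit.

The \textit{type} of $p$ consists of the kind of its last letter and the pattern $p^{-1}x^0|_{B_{2r}}$. We give $e$ a type of its own. There are finitely many types. If $pv\in\cone(p)$, then the type of $pv$ is determined by $v$ and the type of $p$. The \textit{history} of a site with spelling $a_1\cdots a_t$ is the word whose $i$-th symbol is the pair formed by $a_i$ and the type of $a_1\cdots a_i$.

\textbf{Step 2}. We analyze tuples of translates of $x^0$.

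A \textit{placement} $\bp$ consists of sites $p_1,\dots,p_m$ and an index such that the tuple $y(\bp)=(p_j^{-1}x^0)_j$, with this index, lies in $K$. Put $P_j(g)=p_jf_j^{y(\bp)}(g)$. If $g^{-1}y(\bp)\in K$, it comes from a placement $\bp g$ with sites $P_j(g)$. Call $\bp$ \textit{outward} if $e\notin P_j(C_1)$ for all $j$. By Lemma \ref{lem: geometry}(a), there is $R'\geq R$ such that, for outward $\bp$, every site of $P_j(C_1)$ has a prefix in $p_jB_{R'}$.

The \textit{state} of an outward placement consists of its index and the types of the sites $p_jq$, for $q\in B_{R'}$ and $1\leq j\leq m$. There are finitely many states. The state determines the cylinder of $y(\bp)$ and the types of the sites $p_jv$ for $v\in E_j$. By (R), it determines whether $y(\bp)\in\Omega_1$, in which case we call it \textit{good}. A good state determines the maps $f_j^{y(\bp)}$ on $C_1$. For each of the other states, fix a path in $C_1$ along which its tuples leave $K$.

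Fix non-trivial $a\in\Gamma_1$ and $b\in\Gamma_2$, and let $w$ be a high power of $ab$. Then $wC_1\subseteq C_1$, and $P_j(wC_1)$ is far from $p_j$ compared with $R'$ and $\Lambda^2$. If $\bp$ has a good state, then so does $\bp w$, and the second state is a function of the first. After replacing $w$ by a power, we may assume that this function is idempotent. Call its fixed points \textit{stable}.

For each stable state $\alpha$, fix a reference placement $\bp^\alpha$. The set $P_j(wC_1)$ is connected by steps of length at most $\Lambda$ and stays far from $p_jB_{R'}$. So it lies in $\cone(p_jq_j)$ for a single $q_j\in B_{R'}$. For any placement in state $\alpha$, the sites
\begin{equation}\label{eq: axis}
z_t=P_j(w^t)q_j,\qquad t\geq0,
\end{equation}
then satisfy $z_0\prec z_1\prec\cdots$. The piece of history between $z_t$ and $z_{t+1}$ is a word $u_{\alpha,j}$ that depends only on $\alpha$ and $j$.

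\textbf{Step 3}. We choose exits from these periodic rays.

Work with $\bp^\alpha$. For all but countably many ends $\xi$ of $wC_1$, every $P_j(\xi)$ is an infinite reduced word. It has $z_0$ as a prefix. Let $\omega_{\alpha,j}(\xi)$ be the bi-infinite word formed by $\cdots u_{\alpha,j}u_{\alpha,j}$ followed by the history of $P_j(\xi)$ after $z_0$. We claim that ends $\xi_\alpha$ can be chosen so that the words $\omega_{\alpha,j}(\xi_\alpha)$ are not periodic and no two of them are shifts of each other.

Each map $\xi\mapsto\omega_{\alpha,j}(\xi)$ is injective. Choosing the $\xi_\alpha$ one at a time, we thus exclude only countably many ends to avoid periodicity and the words already chosen. It remains to show, for $i\neq j$, that the set of $\xi$ for which $\omega_{\alpha,i}(\xi)$ is a shift of $\omega_{\alpha,j}(\xi)$ is meager.

For such a $\xi$, there are sites $z,z'$ of the same type such that $P_i(\xi)$ is an end of $\cone(z)$ and $P_j(\xi)=\beta P_i(\xi)$, where $\beta=z'z^{-1}$. For fixed $z,z'$ this is a closed condition. Suppose that it holds for all ends of some $g_0C_1\subseteq wC_1$. For each $g\in g_0C_1$, one of $gC_1$ and $gC_2$ lies in $g_0C_1$. So Lemma \ref{lem: geometry}(b) gives
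\[d(P_j(g),\beta P_i(g))\leq\Lambda'\qquad\text{for all }g\in g_0C_1.\]
Moreover, $x^0(\beta v)=x^0(v)$ on $\cone(z)$, and this cone contains all but finitely many sites of $P_i(g_0C_1)$. Choose $g_t$ with $g_tB_t\subseteq g_0C_1$ and $P_i(g_tB_t)\subseteq\cone(z)$. The points $g_t^{-1}y(\bp^\alpha)$ lie in $K$, and any limit point of them has an $(i,j)$-coincidence. This contradicts the hypothesis. The claim now follows from Baire's theorem.

Truncate each $\omega_{\alpha,j}(\xi_\alpha)$ on the right, at a prefix $z_{\alpha,j}\succ z_0$ of $P_j(\xi_\alpha)$. This gives left-infinite words
\[\omega_{\alpha,j}=\cdots u_{\alpha,j}u_{\alpha,j}v_{\alpha,j}.\]
If we truncate far enough, none of them is periodic and none is an initial part of another. To see the latter, note that an overlap must align the positions where periodicity first breaks. It follows that for all large $N$:
\begin{enumerate}
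\item[($*$)] the last $\lfloor N/2\rfloor$ symbols of $\omega_{\alpha,j}$ occur consecutively in $\omega_{\alpha',j'}$ only if $(\alpha,j)=(\alpha',j')$, and then only at the end.
\end{enumerate}
Finally, choose $g_\alpha\in wC_1$ such that $g_\alpha C_1\subseteq wC_1$ and $P_j(g_\alpha C_1)B_r\subseteq\cone(z_{\alpha,j})$ for all $j$.

\textbf{Step 4}. We define $x^*$.

Choose $R_1\geq2r$ as follows. For each $\bp^\alpha$ and $j$, the $r$-neighborhoods of the $P_j$-images of fixed geodesics from $e$ to $w$ and from $e$ to $g_\alpha$ should lie in $z_0B_{R_1}$.

By Lemma \ref{lem: interior}, there are points $y^\alpha\notin\Omega_1$ arbitrarily close to $g_\alpha^{-1}y(\bp^\alpha)$. Take one in the same cylinder such that $P_j(g_\alpha)y_j^\alpha$ agrees with $x^0$ on $z_{\alpha,j}B_{R_1}$ for all $j$. It leaves $K$ along a finite path $\gamma_\alpha\subseteq C_1$. The sites read along $\gamma_\alpha$, translated by $P_j(g_\alpha)$, lie in $\cone(z_{\alpha,j})$. Use (S1), and then splice along this cone. We obtain a point of $Z_n$ that agrees with $P_j(g_\alpha)y^\alpha_j$ on these sites, and differs from $x^0$ only on a finite subset of $\cone(z_{\alpha,j})\setminus z_{\alpha,j}B_{R_1}$. We call this modification the \textit{$(\alpha,j)$-patch}. Let $D$ bound the distance from $z_{\alpha,j}$ to all the sites read or modified, for all $\alpha$ and $j$.

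Let $N$ be large compared with all constants chosen so far. Call a site an \textit{$(\alpha,j)$-trigger} if its history ends with the last $N$ symbols of $\omega_{\alpha,j}$. It then has the same type as $z_{\alpha,j}$. Define $x^*$ from $x^0$ by inserting the translated $(\alpha,j)$-patch at every $(\alpha,j)$-trigger. By ($*$), no site is a trigger for two pairs, and triggers $z\prec z'$ are more than $2D+2r$ apart. Incomparable triggers have disjoint cones. So each ball of radius $r$ meets at most one patch, and $x^*\in Z_n$.

Let $T$ be the set of sites whose history ends with $\lfloor N/3\rfloor$ consecutive symbols of one of the periodic words $\cdots u_{\alpha,j}u_{\alpha,j}$. Let $V$ bound the distances $d(z_0,z_{\alpha,j})$ for the reference placements. Every trigger is within $V$ of $T$, so every modified site is within $D+V$ of $T$. There is $c$, independent of $N$, such that
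\begin{equation}\label{eq: sparse}
|T\cap pB_t|\leq c(t+2)^2\qquad\text{for all $p$ and all }t\leq N/3-2.
\end{equation}
Indeed, write $v\in T\cap pB_t$ as $p'v'$, where $p'$ is the longest common prefix of $p$ and $v$. Then $p'$ is one of the last $t+2$ prefixes of $p$. The word $v'$ has at most $t+1$ letters and is read from one of finitely many periodic words.

\textbf{Step 5}. We show that $x^*$ works if $N$ is large enough.

Let $y\in K$ have coordinates $p_j^{-1}x^*$. Suppose that $y$ stays in $K$ along the paths below. Their lengths are bounded independently of $y$, so it suffices to reach a contradiction.

Let $D'$ be large compared with all constants other than $N$. Fix $a'\in\Gamma_1\setminus\{e,a\}$, and consider the $2^t$ elements $g=a_1b\cdots a_tb$ with $a_i\in\{a,a'\}$. The sets $gC_1$ are disjoint. So for at most $m$ of these elements do we have $e\in p_jf_j^y(gC_1)$ for some $j$. The sites $p_jf_j^y(g)$ are within $O(t)$ of $p_j$. By \eqref{eq: sparse}, for only $O(t^2)$ of the elements is one of these sites within $D'$ of $T$. Choose $t$ so large that some $g$ has neither property, and then $N$ so large that \eqref{eq: sparse} applies. Replace $y$ by $g^{-1}y$.

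Now $x^*=x^0$ on a large ball about each $p_j$. So the sites $p_j$ and the index of $y$ form an outward placement $\bp$. If its state is not good, $y$ leaves $K$ along the path fixed in Step 2, by (R). Otherwise we move by $w$. Thus we may assume that $\bp$ has a stable state $\alpha$ and that $d(z_0,T)>D+R_1+V$ for every $j$, with $z_t$ as in \eqref{eq: axis}.

We claim that $x^*=x^0$ on $z_tB_{R_1}$ for all $t\geq0$. Suppose that the patch at a trigger $z$ modifies a site $v$ of this ball. Then $v\in\cone(z)$ and $R_1<d(v,z)\leq D$. Hence $z\preceq z_t$ and $d(z,z_t)\leq D+R_1$. If at least $N/2$ letters of $z$ come after $z_0$, then the last $\lfloor N/2\rfloor$ symbols of its history occur in $\cdots u_{\alpha,j}u_{\alpha,j}$. This contradicts ($*$). If $z_0\preceq z$ and fewer letters come after $z_0$, then $z_0$ lies in the second half of the trigger word, so $d(z_0,T)\leq V$. If $z\prec z_0$, then $d(z_0,T)\leq D+R_1+V$. Both are impossible, and the claim follows.

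Follow the path from $e$ through $w,w^2,\dots,w^N$ to $w^Ng_\alpha$. By the claim, the choice of $R_1$ and (R), the tuples $y$ and $y(\bp)$ produce the same indices and positions along it. The placement $\bp w^N$ has state $\alpha$. In coordinate $j$, the site that corresponds to $z_{\alpha,j}$ for this placement has a history ending with $u_{\alpha,j}^Nv_{\alpha,j}$. It is therefore an $(\alpha,j)$-trigger, and no other patch meets its cone within distance $D$ of it. So $(w^Ng_\alpha)^{-1}y$ has the same index as $y^\alpha$ and agrees with it on all sites read along $\gamma_\alpha$. By (R), it leaves $K$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: minimal sets}]
For each $n$, there are countably many pairs $(\cD,K)$ in which $\cD$ is a diagonal of a compact twisted power over $Z_n$ and $K\subseteq\cD$ is compact and open. While building the tower, we treat each such pair at infinitely many later stages.

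\textbf{Step 1}. We describe how a pair is treated at stage $N$.

Take the base change to $Z_N$. If the hypotheses of Proposition \ref{prop: key} fail, do nothing. Otherwise let $m$ be the dimension of $\cD$. By the proposition and (R), there is $R_1$ such that a point of $K$ leaves $K$ whenever each of its coordinates agrees on $B_{R_1}$ with a translate of $x^*$. For $i=1,\dots,m$, put
\[Z_{N+i}=Z_{N+i-1}[W_i,\sigma_i],\qquad R_{i+1}=R_i+2\Lambda^2\sigma_i.\]
Here $W_i$ consists of the points whose image in $Z_N$ agrees on $B_{R_i}$ with a translate of $x^*$, and $\sigma_i$ satisfies (T3). The set $W_i$ is non-empty, since $x^*$ lifts to $Z_{N+i-1}$ with any maximal separated sets as markers.

Take any point of $\cD$ over $Z_{N+m}$. For $i=m,\dots,1$ in turn, move it so that its $i$-th coordinate has a marker of the $i$-th new layer at $e$. This moves the other coordinates by at most $2\Lambda^2\sigma_i$. Afterwards the coordinates $i,\dots,m$ agree on $B_{R_i}$ with translates of $x^*$. So every orbit over $Z_{N+m}$ meets the complement of $K$, and the same holds over $Z$.

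\textbf{Step 2}. We check that the resulting tower has the required property.

By Lemma \ref{lem: descent}, $Y$ is a base change from some $Z_n$. Let $K_1\supseteq K_2\supseteq\cdots$ be compact open subsets of $Y^\sim$ with intersection $M$. Since having a coincidence is a closed condition, we may assume that no point of $K_1$ has one. Each $K_i$ is a base change from a finite stage. By compactness, it has no point with a coincidence over $Z_N$ once $N$ is large.

Consider such a stage $N$ at which $K_i$ is treated. The orbits in $M$ never leave $K_i$, so the hypotheses of Proposition \ref{prop: key} must have failed. Hence $K_i$ contains a non-empty compact open invariant set over $Z_N$. By Lemma \ref{lem: degree}, its base change to $Z$ is non-empty. By the same lemma, $K_1$ contains only finitely many compact open invariant sets. So one non-empty such set lies in every $K_i$. It is contained in $M$, and equals $M$ by minimality.
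\end{proof}

\section{Continuous orbit equivalence rigidity for free products}\label{section: coe}

Fix a tower as in Theorem \ref{thm: minimal sets} and an invariant probability measure $\mu$ on $Z$. Let $\cK$ be the class of $\Gamma$-actions that can be presented as a compact twisted power $Y$ over $Z$ such that:
\begin{itemize}
\item $Y$ is minimal and $\deg Y=1$;
\item the action of each $A_i$ on $Y$ is continuous cocycle superrigid.
\end{itemize}
The second condition is vacuous for free groups. By Theorem \ref{thm: ccsr}, $Z\in\cK$. Every member of $\cK$ is a free Cantor action, since $Z$ is free and the maps $f_1^y$ are injective.

\begin{proposition}\label{prop: joinings}
If $Y,Y'\in\cK$, then every minimal subset $M$ of $Y\times Y'$ belongs to $\cK$.
\end{proposition}

\begin{proof}
The product is a compact twisted power. By Theorem \ref{thm: minimal sets}, $M$ is itself a compact twisted power, open in a diagonal of $Y\times Y'$.

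\textbf{Step 1}. We show that $\deg M=1$.

Neither $Y$ nor $Y'$ has coincidences. Otherwise, by minimality, it would be covered by finitely many nowhere dense sets $\{y_j=by_i\}$. So the coincidences on $M$ match a set $J'$ of coordinates of $Y'$ bijectively with a set of coordinates of $Y$. Near each of its points, $M$ consists of all nearby pairs that satisfy fixed equations $y'_j=b_jy_{\bar\jmath}$ for $j\in J'$.

Let $E_0\subseteq Y'\times Y'$ consist of the pairs $(y',y'')$ such that $(y,y')$ and $(y,y'')$ lie in $M$ for some $y$. In such a pair, the two $j$-th coordinates have a coincidence for every $j\in J'$. Let $\cD'$ be the corresponding diagonal of $Y'\times Y'$. The local description of $M$ shows that $E_0$ is a compact open invariant subset of $\cD'$. So are its iterated compositions. They all lie in the compact subset of $\cD'$ where $|b_j|\leq\Lambda'$. By Lemma \ref{lem: degree}, they stabilize at an equivalence relation $E$ that is compact, open and invariant in $\cD'$. Put $q=\deg E$.

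Each $E$-class is a finite union of clopen subsets of slices, where a slice is obtained by fixing the index and the $J'$-coordinates. A normalized invariant measure $\nu$ on $Z$ assigns a mass to each class, through the remaining coordinates. The mass of the class of $y'$ is a locally constant invariant function of $y'$, so it is constant. Integrating over $Y'$, which has mass $1$, we see that it equals $\nu(E)=q$. In the same way, each fiber $\{y':(y,y')\in M\}$ has $\mu$-mass $\deg M$. Such a fiber lies in one $E$-class, so $\deg M\leq q$.

Suppose that $q>1$, and let $\nu$ take values in $\Z/q\Z$. Then every class has mass $0$. Partition $Y'$ into finitely many clopen boxes $U_a\times V_a$ with $U_a\subseteq Z^{J'}$, so small that each set $\{u\}\times V_a$ lies in one class. Then $E$ induces an equivalence relation on $\bigsqcup_aU_a$ which is a finite union of graphs of translations between clopen sets. This relation has a clopen transversal $U$. Hence
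\[1=\nu(Y')=\sum_a\nu(U_a)\nu(V_a)=\int_U\nu(\text{class of }u)\,d\nu(u)=0\]
in $\Z/q\Z$. This is a contradiction, so $q=1$ and $\deg M=1$.

\textbf{Step 2}. We show that each $A_i\act M$ is continuous cocycle superrigid.

Let $M$ have dimension $m$. Its coordinate cocycles $c_j$ are pulled back from $Y$ or $Y'$, so their restrictions to $A_i$ are trivial. Write $c_j(a,y)=L_j(ay)^{-1}\phi_j(a)L_j(y)$ for $a\in A_i$. The homomorphisms $\phi_j$ are quasi-isometric embeddings. They are injective because $A_i$ is torsion-free, and hence bi-Lipschitz.

The map $y\mapsto(L_j(y)y_j)_j$ is an $A_i$-equivariant local homeomorphism from $M$ to $Z^m$ that locally preserves $\mu$. The cardinality of its fibers is locally constant and invariant. By Theorem \ref{thm: ccsr} it is constant, and so it equals $\mu(M)=1$. Thus this map is a conjugacy, and Theorem \ref{thm: ccsr} finishes the proof.
\end{proof}

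\begin{proposition}\label{prop: rearrangements}
Let $Y\in\cK$ and let $H\act Y$ be a rearrangement. Then $H\cong\Gamma$. Under any such isomorphism, the new action belongs to $\cK$.
\end{proposition}

\begin{proof}
\textbf{Step 1}. We show that $H$ is torsion-free.

An element of prime order $q$ acts freely, so it cyclically permutes a partition of $Y$ into $q$ clopen sets. A normalized invariant measure on $Z$ with values in $\Z/q\Z$ then gives $\deg Y\equiv0\pmod q$, which is false. So we may write $H=H_1*\cdots*H_{k'}*\F_{l'}$ as in \eqref{eq: grushko}.

\textbf{Step 2}. We match the one-ended factors.

For $a\in A_i$, write the orbit cocycle as $c(a,y)=L_i(ay)^{-1}\delta_i(a)L_i(y)$. The homomorphism $\delta_i$ has finite kernel, so it is injective. By Kurosh's theorem, we may conjugate it so that $\delta_i(A_i)\subseteq H_{j(i)}$ for some $j(i)$. The map $\psi_i(y)=L_i(y)y$ satisfies $\psi_i(ay)=\delta_i(a)\psi_i(y)$. In particular, $A_iy$ lies in a bounded neighborhood of $H_{j(i)}\psi_i(y)$, for the word metric on the orbit.

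Fix $j$ and $y^*\in Y$. By Lemma \ref{lem: geometry}(c), $H_jy^*$ lies in a bounded neighborhood of some $A_iy$, and hence of $H_{j(i)}\psi_i(y)$. So $j(i)=j$ and $y^*\in H_j\psi_i(y)$. If also $j(i')=j$ and $y^*\in H_j\psi_{i'}(y')$, then $A_{i'}y'$ lies in a bounded neighborhood of $A_iy$. So $i'=i$ and $y'\in A_iy$.

Let $i$ range over the indices with $j(i)=j$, and let $h$ range over representatives of $H_j/\delta_i(A_i)$. By the last paragraph and freeness, the maps $h\psi_i$ are injective and their images partition $Y$. Each image has $\mu$-measure $1$. So there is exactly one such $i$, and for it $\delta_i:A_i\to H_j$ and $\psi_i:Y\to Y$ are bijective. Hence $k'=k$, and after renumbering, $H_i\act Y$ is conjugate to $A_i\act Y$.

\textbf{Step 3}. We match the free factors.

Groups with orbit equivalent free probability measure preserving actions have the same $\ell^2$-Betti numbers \cite{Ga}. By \cite{CG},
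\[\beta_1^{(2)}(\Gamma)=\sum_i\beta_1^{(2)}(A_i)+k+l-1,\]
and likewise for $H$. These numbers are finite because the groups are finitely generated. So $l'=l$ and $H\cong\Gamma$.

Fix any isomorphism. Composing the coordinate cocycles with $c'$ presents the new action as a twisted power on the same set $Y$. It is minimal and has degree $1$. By Kurosh's theorem, the isomorphism carries each $A_i$ onto a conjugate of some $H_j$. By Step 2, this subgroup acts in a continuous cocycle superrigid way.
\end{proof}

\begin{thm}\label{thm: free products}
Let $\Gamma$ be a finitely generated torsion-free group that is a non-trivial free product. Some inverse limit of members of $\cK$ is a free minimal Cantor action that is continuous orbit equivalence superrigid.
\end{thm}

\begin{proof}
\textbf{Step 1}. We construct the limit.

A compact twisted power over $Z$ is given by a compact open set and finitely many locally constant functions. So $\cK$ is countable up to isomorphism. There are only countably many factor maps between two of its members. Indeed, the graph of such a map is minimal, and so is a compact open subset of one of finitely many diagonals. By Proposition \ref{prop: joinings}, any two members of $\cK$ have a common extension in $\cK$. Taking a minimal subset of a fiber product, we can also complete any two factor maps with the same target to a commuting square in $\cK$.

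A diagonal enumeration now gives an inverse sequence $Y_1\leftarrow Y_2\leftarrow\cdots$ of factor maps in $\cK$ with the following property.
\begin{enumerate}
\item[(F)] For every $n$ and every factor map $\pi:Y\to Y_n$ with $Y\in\cK$, there are $n'>n$ and a factor map $\theta:Y_{n'}\to Y$ such that $\pi\theta$ is the bonding map.
\end{enumerate}
Its limit $X$ is a free minimal Cantor action.

Any other sequence $(Y_n')$ in $\cK$ that satisfies (F) has a conjugate limit. Indeed, apply (F) for $(Y'_n)$ to a common extension of $Y_1$ and $Y_1'$. This gives a factor map $Y'_{n_1}\to Y_1$. Applying (F) alternately to the two sequences gives factor maps
\[Y_1\leftarrow Y'_{n_1}\leftarrow Y_{n_2}\leftarrow Y'_{n_3}\leftarrow\cdots,\]
in which the composite of any two consecutive maps is a bonding map.

\textbf{Step 2}. We show that $X$ is superrigid.

Let $H\act X$ be a rearrangement, with cocycles $c$ and $c'$. Both groups are finitely generated. So the values of $c$ and $c'$ on generators factor through $Y_n$ for all large $n$, and we may assume this holds for all $n$. Since $X\to Y_n$ is onto, the cocycle identity shows that the $H$-action descends to a rearrangement of each $Y_n$. By Proposition \ref{prop: rearrangements}, we may identify $H$ with $\Gamma$. Write $*$ for the new action and $Y_n^*$ for $Y_n$ equipped with it. Then $Y_n^*\in\cK$.

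We check (F) for $(Y_n^*)$. Let $\pi:Y\to Y_n^*$ be a factor map with $Y\in\cK$, and write $*$ for the action on $Y$ as well. The formula
\[g\cdot y=c(g,\pi(y))*y\]
defines a rearrangement of $Y$, with inverse cocycle $c'(h,\pi(y))$. By Proposition \ref{prop: rearrangements} it belongs to $\cK$, and $\pi$ is a factor map from it onto $Y_n$. So (F) gives a factor map $\theta:Y_{n'}\to(Y,\cdot)$ such that $\pi\theta$ is the bonding map. Then
\[\theta(h*y)=\theta(c'(h,y)y)=c'(h,\pi\theta(y))\cdot\theta(y)=h*\theta(y).\]
Thus $(Y_n^*)$ satisfies (F). By Step 1, its limit $H\act X$ is conjugate to $\Gamma\act X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By \eqref{eq: grushko}, the group is one-ended, a non-trivial free product, or $\Z$. The first two cases are covered by Theorems \ref{thm: one end} and \ref{thm: free products}.

For $\Z$, take a Sturmian subshift with irrational rotation number $\alpha$. Its clopen sets have measures in $\Z+\alpha\Z$, so none has measure $1/q$ with $q\geq2$. Hence the group $H$ of any rearrangement is torsion-free. It is also bi-Lipschitz equivalent to $\Z$, so $H\cong\Z$. By \cite{BT}, two continuously orbit equivalent minimal Cantor homeomorphisms are conjugate, up to replacing one by its inverse.
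\end{proof}

\section{Questions}\label{section: questions}

Our methods leave the following open.

1. Does Theorem \ref{thm: main} hold for countable torsion-free groups that are not finitely generated?

2. The actions above are inverse limits of subshifts. Does $\F_2$ have a free minimal subshift that is continuous orbit equivalence superrigid?

3. Which groups with torsion and infinitely many ends have a minimal, topologically free Cantor action that is continuous orbit equivalence superrigid?

\end{document}
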